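\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\dP}{\mathbb P}
\newcommand{\dE}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\TC}{\mathsf{TC}^0}
\newcommand{\NC}{\mathsf{NC}^1}
\DeclareMathOperator{\BP}{BP}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ov}{ov}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Sparse random hypergraphs: Community detection beyond\\ belief propagation is $\NC$-hard}
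\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of outperforming belief propagation in the sparse $q$-uniform Hypergraph Stochastic Block Model (HSBM), with $r$ communities, a general positive probability tensor, and a fraction $\eps\ge0$ of revealed labels. We prove that an estimator whose accuracy exceeds the belief propagation prediction by a constant can evaluate every Boolean formula of logarithmic depth on every input. In the reduction, each bit of the hypergraph depends on a bounded number of input bits. Hence, unless $\TC=\NC$, belief propagation is optimal among constant-depth threshold circuits for all but countably many $\eps$. For circuits with $\mathrm{MOD}_p$ gates the same holds unconditionally. In particular, the Kesten--Stigum threshold is a transition in computational complexity. Above it, weak recovery from any positive fraction of revealed labels is in $\AC$. Below it, weak recovery from few or no revealed labels is $\NC$-hard. To our knowledge, this is the first worst-case to average-case reduction that locates the threshold in the bounded-degree block model, even for graphs. The reduction does not rule out general polynomial-time algorithms.
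\end{abstract}

\section{Introduction}

The theory of community detection in sparse networks is organized around a prediction of Decelle, Krzakala, Moore and Zdeborov\'a \cite{DKMZ}: in the stochastic block model, no efficient algorithm is more accurate than belief propagation (BP). In particular, efficient recovery should be possible exactly above the Kesten--Stigum threshold, where the uninformative fixed point of BP becomes unstable. Angelini et al.\ \cite{ACKZ} extended this picture to hypergraphs, and Zhang, Moore and Zdeborov\'a \cite{ZMZ} to the case where some labels are revealed; see also \cite{KMS}.

That the threshold can be reached is now a theorem. It was proved for graphs in \cite{Mas,MNS18,BLM,AS} and for hypergraphs with two communities in \cite{PZ}. Stephan and Zhu \cite{SZ} treated general probability tensors with the non-backtracking operator, and their method was recently extended to non-uniform hypergraphs \cite{FSZ}.

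The converse is much less understood. In some models recovery below the threshold is impossible for statistical reasons \cite{MNS15,GuP}. In others it is possible in exponential time. Examples include graphs with many communities \cite{AS,BMNN}, and hypergraphs with two communities and large hyperedges \cite{GuPa}. For those models, any converse has to be computational. The main evidence consists of lower bounds for low-degree polynomials \cite{HS,BBKMW,SW,CMSW} and of consequences of the low-degree conjecture \cite{DHSS,Li}. Reductions from variants of planted clique apply to dense block models \cite{BB}, and start from an average-case assumption.

A different approach was proposed by Moitra, Mossel and Sandon \cite{MMS}, for the problem of guessing the root of a broadcast tree from its leaves. They constructed a chain with $16$ labels and second eigenvalue zero for which this problem is $\NC$-complete, and conjectured that the same is true everywhere below the threshold. Low-degree lower bounds on trees were later obtained in \cite{KM,HM}.

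In this paper we give a reduction from worst-case formula evaluation to community detection in the block model itself. It applies to every positive probability tensor satisfying the usual degree condition. It also identifies the accuracy at which hardness begins, on both sides of the threshold: it is the accuracy of BP.

\subsection{Hypergraph stochastic block model}

We use the parametrization of \cite{SZ}, with independent labels. Fix integers $q,r\ge2$, a probability vector $\pi$ on $[r]$, and a symmetric tensor $\mathbf P=(p_{a_1,\dots,a_q})$. All entries of $\pi$ and $\mathbf P$ are positive and do not depend on $n$. We write $\pi_{\min}$, $p_{\min}$, $p_{\max}$ for the extreme entries.

\begin{definition}[HSBM with revealed labels]
The labels $(\sigma_x)_{x\in[n]}$ are i.i.d.\ with law $\pi$. Given the labels, each $q$-subset $e$ of $[n]$ is a hyperedge of $G$ independently, with probability $p_{\sigma(e)}/\binom n{q-1}$. Each label is revealed independently with probability $\eps\in[0,1)$. An \emph{instance} consists of $G$ and the revealed labels. It is written with one bit per $q$-subset and $r$ bits per vertex.
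\end{definition}

The following condition, which prevents the degrees from giving the labels away, is in force throughout.

\begin{assumption}[Constant average degree]\label{as:deg}
There is a number $d$ such that $\sum_{\underline b\in[r]^{q-1}}p_{a,\underline b}\prod_{j}\pi_{b_j}=d$ for every $a\in[r]$.
\end{assumption}

The \emph{signal matrix} is $Q_{ab}=\pi_b\sum_{\underline c\in[r]^{q-2}}p_{a,b,\underline c}\prod_j\pi_{c_j}$. It is self-adjoint for the inner product $\langle y,y'\rangle_\pi=\sum_a\pi_ay_ay'_a$. We order its eigenvalues as $d=\mu_1>|\mu_2|\ge\dots\ge|\mu_r|$ and set
\[
\theta=\frac{(q-1)\mu_2^2}{d}.
\]
The Kesten--Stigum threshold is $\theta=1$.

\subsection{Belief propagation}

\begin{definition}[Galton--Watson hypertree]
The root $\rho$ of $T$ has a label $\sigma_\rho$ of law $\pi$. A vertex with label $a$ has $\Poi(d)$ child hyperedges. Each of them contains $q-1$ new vertices, whose labels are $\underline b$ with probability $p_{a,\underline b}\prod_j\pi_{b_j}/d$. Each vertex $x$ carries an independent uniform mark $U_x\in[0,1]$, and is \emph{$\eps$-revealed} if $U_x\le\eps$.
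\end{definition}

By Assumption \ref{as:deg}, the shape of $T$ is independent of $\sigma_\rho$, and each label has law $\pi$. We write $|x|$ for the depth of $x$ and $T_h$ for the hypertree cut at depth $h$. The \emph{leaves} of $T_h$ are its vertices of depth $h$.

Let $\beta^{(k)}_\eps$ be the conditional law of $\sigma_\rho$ given $T_k$ and the $\eps$-revealed labels at depth less than $k$. This is the output of $k$ rounds of BP started from uninformative messages. It is a martingale in $k$, and we call its limit $\beta_\eps$.

To measure accuracy, fix a finite set $\cA$ of outputs and a function $u:[r]\times\cA\to[0,1]$. An \emph{estimator} is a possibly randomized map from instances to vectors $\hat\sigma\in\cA^n$. Its \emph{score} is $\frac1n\sum_x\dE\, u(\sigma_x,\hat\sigma_x)$. For example, $u(a,\alpha)=\ind\{a=\alpha\}$ gives the expected fraction of correct labels. The score of BP is
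\[
\BP(\eps)=\dE\, V(\beta_\eps),\qquad\text{where}\quad V(\beta)=\max_{\alpha\in\cA}\sum_a\beta(a)u(a,\alpha).
\]
This function of $\eps$ is nondecreasing. Its right limit $\BP(\eps+)$ therefore equals $\BP(\eps)$ for all but countably many $\eps$.

\subsection{Circuit classes}

All classes are non-uniform. The class $\AC$ consists of circuit families of constant depth and polynomial size, with AND, OR and NOT gates of unbounded fan-in. Adding majority gates gives $\TC$. A \emph{formula} is a tree of binary Boolean gates whose leaves are variables, and $\NC$ consists of the families of formulas of logarithmic depth. One has $\TC\subseteq\NC$, and it is a standard conjecture that the inclusion is strict. We allow randomized circuits, that is, probability distributions over circuits.

A \emph{path} of length $j$ is a sequence $(x_0,e_1,x_1,\dots,e_j,x_j)$ of distinct vertices and distinct hyperedges with $x_{i-1},x_i\in e_i$. A circuit is \emph{path-assisted} if, for some constant $C$, it also receives the sorted list of all paths of length at most $C\log n$ in $G$, padded or truncated to a fixed polynomial length. The matrices used by the spectral algorithms of \cite{Mas,PZ} are obtained by counting such paths.

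\section{Main results}

\subsection{A worst-case to average-case reduction}

Our first result is unconditional, and places no restriction on the estimator.

\begin{theorem}[Reduction]\label{thm:red}
Fix $\eps\in[0,1)$ and $\eta>0$. There are constants $c,K_0>0$ such that the following holds for large $n$. Let $\hat\sigma$ be an estimator with score at least $\BP(\eps+)+\eta$. Then there are a vertex $v$, a set $A\subset\cA$, and numbers $P_0,P_1$ with $P_1-P_0\ge\eta/4$, with the following property. For every $M$ and every formula $f:\{0,1\}^M\to\{0,1\}$ of depth at most $c\log n$, there is a random map $\Psi$ from $\{0,1\}^M$ to instances such that:
\begin{enumerate}
\item for every $w\in\{0,1\}^M$, we have $\dP\big(\hat\sigma_v(\Psi(w))\in A\big)=P_{f(w)}$;
\item for every outcome of $\Psi$, each bit of $\Psi(w)$ depends on at most $K_0$ bits of $w$.
\end{enumerate}
Moreover, for each $C$ there is a $C'$ for which we may also require the following. For every outcome of $\Psi$, the hypergraphs of all the $\Psi(w)$ lie in a single hypergraph with at most $n^{C'}$ paths of length at most $C\log n$.
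\end{theorem}

\subsection{Optimality of belief propagation}

\begin{theorem}[Accuracy of constant-depth circuits]\label{thm:opt}
Fix $\eps\in[0,1)$ and $\eta>0$.
\begin{enumerate}
\item Some $\AC$ family has score at least $\BP(\eps)-\eta$ for all large $n$.
\item If a $\TC$ family, even a path-assisted one, has score at least $\BP(\eps+)+\eta$ for all large $n$, then $\TC=\NC$.
\item For each prime $p$ and each depth $\Delta$ there is a $\delta>0$ such that, for large $n$, every circuit of depth $\Delta$ and size $\exp(n^\delta)$ with AND, OR, NOT and $\mathrm{MOD}_p$ gates has score less than $\BP(\eps+)+\eta$.
\end{enumerate}
\end{theorem}

Thus, for all but countably many $\eps$, the supremum of the scores achievable by these circuits is exactly $\BP(\eps)$, provided $\TC\ne\NC$ in the case of threshold circuits. No assumption is made on $\theta$ or on the number of fixed points of BP. In particular, the theorem covers models in which BP is informative but is not Bayes-optimal.

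\subsection{The Kesten--Stigum threshold}

For $\hat\sigma\in[r]^n$, define the overlap
\[
\ov(\sigma,\hat\sigma)=\max_{\tau\in\mathfrak S_r}\frac1n\sum_{x\in[n]}\frac{\ind\{\tau(\hat\sigma_x)=\sigma_x\}}{r\pi_{\sigma_x}}.
\]
For uniform $\pi$ this is the overlap of \cite{SZ}. A guess that ignores the instance has overlap $1/r+o(1)$.

\begin{theorem}[Sharp threshold]\label{thm:KS}
\leavevmode
\begin{enumerate}
\item If $\theta>1$, there is an $\eta>0$ such that, for every $\eps>0$, some $\AC$ family has $\dE\ov\ge1/r+\eta$ for all large $n$.
\item If $\theta<1$, then for every $\eta>0$ there is an $\eps_0>0$ such that the following holds for all $\eps\in[0,\eps_0]$. If a $\TC$ family, even a path-assisted one, has $\dE\ov\ge1/r+\eta$ for all large $n$, then $\TC=\NC$. The circuits of Theorem \ref{thm:opt}(3), with $\delta$ small enough, have $\dE\ov<1/r+\eta$ for large $n$.
\end{enumerate}
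\end{theorem}

\begin{remark}
The case $\eps=0$ of part (2) is the weak recovery problem studied in \cite{ACKZ,SZ}. The statement is of interest in the models of \cite{AS,BMNN,GuPa}, where that problem can be solved below the threshold with unlimited computation.
\end{remark}

\subsection{Discussion}

\paragraph{Polynomial time.} The prediction of \cite{DKMZ,ACKZ} concerns all efficient algorithms, and we do not prove it. Our reduction places the formula in a tree-like neighborhood of one vertex. Given its boundary, that neighborhood can be decoded efficiently, so hardness for polynomial time would need a different construction.

\paragraph{Remaining cases.} We do not decide the case $\theta=1$, nor the gap between $\BP(\eps)$ and $\BP(\eps+)$ at a discontinuity. For $\theta>1$ the point $\eps=0$ is such a discontinuity, and we make no claim there about constant-depth algorithms. The positivity of $\mathbf P$ is used in an essential way.

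\paragraph{Trees.} If one omits the step from hypertrees to hypergraphs, the proof applies to guessing the root of $T_h$ from its leaves. This is the Poisson version of the problem posed in \cite{MMS}.

\subsection{Proof overview and technical novelties}

The reduction chooses the labels outside a neighborhood of $v$ of depth $\Theta(\log n)$. It then only has to produce the labels on the boundary of that neighborhood, with the law they have when $\sigma_v$ encodes $f(w)$. The hyperedges outside can be sampled from these labels. The coupling behind this step goes back to Mossel, Neeman and Sly \cite{MNS15}, who used it for an information-theoretic bound. We use the fact that it is a local computation.

The boundary labels form a randomized encoding of $f$ in the sense of \cite{IK}. As in \cite{MMS}, we build it from the top down: each label is a function of $w$, and the functions become simpler with depth. The construction of \cite{MMS} relies on a group structure designed into the chain. For a general model there are two obstacles.

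First, each boundary label is slightly correlated with the root. If the encoding were exact, averaging many copies of one boundary label would compute $f$. Nor can errors be tolerated at each step, because they add up over polynomially many vertices. We therefore keep the encoding exact, but conditionally on a \emph{hint} that does not depend on $w$. Every $\ell$ generations, the hint reveals a label with small probability, in a way that cancels the bias of each single descendant (Lemma \ref{lem:equal}). The total information leaked about the root is at most what BP obtains from slightly more revealed labels. This is in the spirit of robust reconstruction \cite{JM}, and it is the reason that the accuracy of BP appears. The stability estimate that we need (Lemma \ref{lem:stable}) is a variant of the pinning argument of \cite{Mon}.

Second, there is no algebraic structure with which to simplify the functions. We replace a function by a random simpler one that rarely disagrees with it, much as in near-unanimity interpolation \cite{BaPi}. We then cancel the error exactly, using the positivity of $\mathbf P$ and a sharing of signs between two groups of descendants (Lemma \ref{lem:sim}).

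Section \ref{sec:prelim} recalls how to compare observations. Section \ref{sec:structure} states the encoding as Proposition \ref{prop:main}, and Section \ref{sec:proofs} deduces Theorems \ref{thm:red} and \ref{thm:opt}. The coupling is proved in Section \ref{sec:local}. Sections \ref{sec:stable}--\ref{sec:propproof} prove Proposition \ref{prop:main}. Theorem \ref{thm:KS} is proved in Appendix \ref{sec:KS}.

\section{Preliminaries}\label{sec:prelim}

The \emph{belief} of a random variable $\omega$ is the conditional law $\beta_\omega$ of $\sigma_\rho$ given $\omega$. The law $\nu$ of a belief has barycenter $\pi$. It determines the joint law of label and belief, since $\dP(\sigma_\rho=a,\ \beta_\omega\in\mathrm d\beta)=\beta(a)\,\nu(\mathrm d\beta)$. We write $\nu_\eps$ for the law of $\beta_\eps$.

A \emph{test function} is a continuous concave function $g$ on the simplex that vanishes at the point masses. In particular $g\ge0$. We write $\nu\preceq\nu'$ if $\nu(g)\ge\nu'(g)$ for all test functions. Both laws have the same barycenter, so this is the convex order. It means that $\nu'$ is the more informative law \cite{Bla}. By Strassen's theorem \cite{Str}, it is equivalent to the existence of a coupling $(\beta,\beta')$ of $\nu$ and $\nu'$ with $\dE[\beta'\mid\beta]=\beta$. Revealing $\sigma_\rho$ independently with probability $s$ multiplies $\nu(g)$ by $1-s$.

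Suppose that we observe $T_1$ and, for each child of $\rho$, a conditionally independent observation of its label whose belief has law $\nu$. Let $\cB\nu$ be the law of the resulting belief about $\sigma_\rho$. If $\nu\preceq\nu'$, then Strassen's coupling produces the first observations from the second, so $\cB\nu\preceq\cB\nu'$.

The next lemma says that revealing the root on a rare event costs little, however the event is chosen.

\begin{lemma}\label{lem:rare}
Let $\beta$ be a belief and $E$ an event with $\dP(E)\le s\,\pi_{\min}\,\dP(\beta=\pi)$. Then $\dE[g(\beta)\ind_{E^c}]\ge(1-s)\,\dE g(\beta)$ for every test function $g$.
\end{lemma}

\begin{proof}
For each $\beta$ in the simplex, $\pi=\pi_{\min}\beta+(1-\pi_{\min})\beta'$ for some $\beta'$ in the simplex. Hence $g(\beta)\le g(\pi)/\pi_{\min}$, and
$\dE[g(\beta)\ind_E]\le s\,\dP(\beta=\pi)\,g(\pi)\le s\,\dE g(\beta)$.
\end{proof}

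\section{Encoding formulas in the hypertree}\label{sec:structure}

Fix $\eps$. Let $O_h$ consist of $T_h$, the $\eps$-revealed vertices of depth less than $h$ with their labels, and the labels of all the leaves. A \emph{$K$-junta} is a function of $w\in\{0,1\}^M$ that depends on at most $K$ coordinates.

\begin{definition}[Hint]\label{def:hint}
Let $\cC$ be a class of functions $\{0,1\}^M\to[r]$, where $M$ may vary. A random variable $\omega$, defined jointly with $(\sigma_\rho,O_h)$, is a \emph{hint of height $h$ and locality $K$ for $\cC$} if the following hold.
\begin{enumerate}
\item $\omega$ determines all of $O_h$ except the labels of the leaves.
\item For almost every $\omega$, and every $F\in\cC$ with values in the support of $\beta_\omega$, there is a random family $(Y_x)_{|x|=h}$ of $K$-juntas such that, for every $w$,
\[
(Y_x(w))_{|x|=h}\ \sim\ \mathrm{Law}\big((\sigma_x)_{|x|=h}\ \big|\ \omega,\ \sigma_\rho=F(w)\big).
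\]
\end{enumerate}
\end{definition}

If $\beta_\omega$ is a point mass, then $F$ is constant and condition (2) holds with constant functions $Y_x$. The difficulty is to construct a hint that says little about the root.

\begin{proposition}\label{prop:main}
Let $0\le\eps<\eps'<1$. There are integers $K,H$ such that the following holds for every $k\ge0$. There is a hint of height $Hk$ and locality $K$ for the class of all $[r]$-valued functions of one formula of depth at most $k$, and the law $\nu$ of its belief satisfies $\nu\preceq\nu_{\eps'}$.
\end{proposition}

\section{Proof of Theorems \ref{thm:red} and \ref{thm:opt}}\label{sec:proofs}

Fix $v\in[n]$. We turn $O_h$ into an instance as follows.
\begin{enumerate}
\item Map the vertices of $T_h$ into $[n]$ by a uniform injection that sends $\rho$ to $v$. Let $I$ be the image of the vertices of depth less than $h$.
\item Give i.i.d.\ labels of law $\pi$ to the vertices outside the image of $T_h$. All labels outside $I$ are now available.
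\item Include the hyperedges of $T_h$, and no other hyperedge that meets $I$. For each $q$-set $e$ disjoint from $I$, draw a uniform variable $W_e\in[0,1]$, and include $e$ if $W_e\le p_{\sigma(e)}/\binom n{q-1}$.
\item Reveal labels in $I$ according to $O_h$. Reveal each other label with probability $\eps$.
\end{enumerate}
Let $G^+$ consist of the hyperedges of $T_h$, together with the $q$-sets disjoint from $I$ for which $W_e\le p_{\max}/\binom n{q-1}$. We \emph{abort}, and return the empty instance, if $T_h$ has more than $n^{1/4}$ vertices, or if $G^+$ has more than $n^{C'}$ paths of length at most $C\log n$. Neither $G^+$ nor the decision to abort depends on the labels of the leaves.

\begin{lemma}[Embedding]\label{lem:embed}
There is a $c_1>0$, and for each $C$ a $C'$, such that the following holds uniformly in $v$ and $h\le c_1\log n$. The pair formed by this instance and $\sigma_\rho$ is within total variation distance $o(1)$ of the pair formed by an HSBM instance and $\sigma_v$.
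\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:red}]
Choose $\eps'>\eps$ with $\BP(\eps')\le\BP(\eps+)+\eta/4$, and take $K,H$ from Proposition \ref{prop:main}. Put $c=c_1/H$, $k=\lfloor c\log n\rfloor$ and $h=Hk$, and let $\omega$ be the corresponding hint. The function $V$ is convex, so $\dE V(\beta_\omega)\le\BP(\eps')$.

Choose $v$ with $\dE u(\sigma_v,\hat\sigma_v)\ge\BP(\eps+)+\eta$. Run the estimator on the instance built from $O_h$, with fresh randomness, and call its output at $v$ $\alpha$. By Lemma \ref{lem:embed}, for large $n$,
\begin{equation}\label{eq:adv}
\dE u(\sigma_\rho,\alpha)\ge\BP(\eps+)+3\eta/4\ge\dE V(\beta_\omega)+\eta/2 .
\end{equation}

Let $\mathcal L_{\omega,a}$ be the law of $\alpha$ given $\omega$ and $\sigma_\rho=a$. Suppose that, almost surely, the laws $\mathcal L_{\omega,a}$ with $a$ in the support of $\beta_\omega$ were all within total variation distance $\eta/4$ of each other. Replacing them all by one of them would change the left side of \eqref{eq:adv} by at most $\eta/4$, and would make it at most $\dE V(\beta_\omega)$. This contradicts \eqref{eq:adv}. We can therefore fix a value of $\omega$ at which Definition \ref{def:hint}(2) holds, two labels $a_0,a_1$ in the support of $\beta_\omega$, and a set $A$, such that the numbers $P_j=\mathcal L_{\omega,a_j}(A)$ satisfy $P_1-P_0\ge\eta/4$.

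Given $f$, apply Definition \ref{def:hint} to $F(w)=a_{f(w)}$. Let $\Psi(w)$ be the instance built from $\omega$ and the leaf labels $Y_x(w)$, using the same embedding randomness for all $w$. Then $\hat\sigma_v(\Psi(w))$ has law $\mathcal L_{\omega,F(w)}$, which proves (1). Each bit of the instance depends on at most $q$ leaf labels, so (2) holds with $K_0=qK$. Finally, the hypergraphs of the $\Psi(w)$ are all empty if we abort, and all contained in $G^+$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
(1) Choose $k$ with $\dE V(\beta^{(k)}_\eps)\ge\BP(\eps)-\eta/3$. Choose $N_0$ such that $T_k$ has more than $N_0$ vertices with probability at most $\eta/3$. For each vertex $v$, consider the hyperedges that meet the ball of radius $k-1$ around $v$, and the revealed labels in that ball. If they form a hypertree with at most $N_0$ vertices, output the element of $\cA$ that is optimal for the corresponding belief $\beta^{(k)}_\eps$. Otherwise output a fixed element.

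There are finitely many such marked hypertrees. Each is recognized by an OR, over tuples of vertices, of an AND of input literals. So the estimator is in $\AC$. By Lemma \ref{lem:embed}, its score is at least $\BP(\eps)-2\eta/3-o(1)$.

(2) Let $f$ be a formula of depth $O(\log M)$ on $M$ variables. Choose $n$ polynomial in $M$ so that Theorem \ref{thm:red} applies. Take $O(M/\eta^2)$ independent copies of $\Psi$ and of the circuit. By Hoeffding's inequality and a union bound over $w$, we can fix all the randomness so that, for every $w$, the fraction of copies with output in $A$ is within $\eta/16$ of $P_{f(w)}$. One threshold gate then returns $f(w)$. The fixed maps $\Psi$ have constant depth and polynomial size, so $f$ is computed in $\TC$.

For a path-assisted circuit, we must also compute the list of paths. There are at most $n^{C'}$ candidates, which are fixed along with the randomness. The presence of a candidate is an AND of bits of $\Psi(w)$. Its position in the sorted list is the number of earlier candidates that are present. Both are computable in $\TC$.

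(3) Suppose that such a circuit has score at least $\BP(\eps+)+\eta$. Let $f$ be $\mathrm{MOD}_{p'}$ for a prime $p'\ne p$, on $M=\lfloor n^{c'}\rfloor$ variables. For small $c'>0$ it has a formula of depth at most $c\log n$. Argue as in (2). The last gate only has to separate two fractions that differ by a constant, which can be done in $\AC$ \cite{Ajt}. We obtain a circuit for $f$ of depth $\Delta'=\Delta+O(1)$ and size $n^{O(1)}\exp(n^\delta)$, with AND, OR, NOT and $\mathrm{MOD}_p$ gates. By the Razborov--Smolensky theorem \cite{Raz,Smo}, every such circuit has size $\exp(\Omega(M^{1/(2\Delta')}))$. This is a contradiction when $\delta<c'/(2\Delta')$ and $n$ is large.
\end{proof}

\section{Local analysis}\label{sec:local}

\begin{proof}[Proof of Lemma \ref{lem:embed}]
Put $N=\binom n{q-1}$, and ignore for now the abort caused by $G^+$. In both models, let $\sigma$ be the vector of all $n$ labels. Let $I$ be the set of vertices at distance less than $h$ from $v$, and let $\cE$ be the set of hyperedges that meet $I$. Generate the HSBM from uniform variables $W_e$ as well. Given $(\sigma,\cE)$, the variables $W_e$ with $e\cap I=\emptyset$ and the set of revealed vertices have the same law in the two models. It thus suffices to compare the laws of $(\sigma,\cE)$.

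Call $(\sigma,\cE)$ \emph{regular} if $\cE$ is a hypertree with at most $n^{1/4}$ vertices, and all label frequencies in $\sigma$ are within $n^{-1/3}$ of $\pi$. For small $c_1$, the expected number of vertices of $T_h$ is at most $n^{1/5}$ when $n$ is large. So the constructed pair is regular with probability $1-o(1)$.

Fix a regular pair with $m$ hyperedges. If $x\in I$ has $k_x$ child hyperedges, the pair arises from $((q-1)!)^m\prod_{x\in I}k_x!$ ordered hypertrees with injections. Its probability in the construction is therefore
\[
\prod_{x\in[n]}\pi_{\sigma_x}\cdot\prod_{e\in\cE}p_{\sigma(e)}\cdot
\frac{((q-1)!)^m}{(n-1)(n-2)\cdots(n-(q-1)m)}\cdot \exp(-d|I|).
\]
Its probability in the HSBM is
\[
\prod_{x\in[n]}\pi_{\sigma_x}\cdot\prod_{e\in\cE}p_{\sigma(e)}\cdot\frac1{N^m}\cdot
\prod_{e\notin\cE,\ e\cap I\ne\emptyset}\Big(1-\frac{p_{\sigma(e)}}N\Big).
\]
The third factors have ratio $1+O(m^2/n)$. By Assumption \ref{as:deg} and regularity,
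\[
\sum_{e\cap I\neq\emptyset}\frac{p_{\sigma(e)}}N=d|I|+O\big(|I|n^{-1/3}+|I|^2/n\big),
\]
so the last factors have ratio $1+O(n^{-1/12})$. The two laws are thus at distance $o(1)$.

When the coupling succeeds, $G^+$ is contained in the hypergraph $\{e:W_e\le p_{\max}/N\}$ of the HSBM. The expected number of paths of length $j$ in the latter is at most $n((q-1)p_{\max})^j$. By Markov's inequality, the abort caused by $G^+$ has probability $o(1)$ if $C'$ is large enough.
\end{proof}

\section{A stable fixed point of belief propagation}\label{sec:stable}

Fix $\eps<\eps'$ and put $s_0=(\eps'-\eps)/2$. Choose an integer $D\geq1$ with
\[
\dP(\Poi(d)>D)\le s_0\,\pi_{\min}e^{-d}.
\]
Call a vertex \emph{$(t,D)$-revealed} if $U_x\le t$ or if it has more than $D$ child hyperedges. Let $\cF_t$ be generated by $T$, the marks that are at most $t$, and the labels of the $(t,D)$-revealed vertices. Let $\beta_{t,D}$ be the belief given $\cF_t$, and $\nu_{t,D}$ its law.

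Changing the label of the root changes the likelihood contributed by one child hyperedge by a factor of at most $p_{\max}/p_{\min}$. Hence $\beta_{t,D}$ is either a point mass, or has all entries at least
\begin{equation}\label{eq:kappa}
\kappa=\pi_{\min}(p_{\min}/p_{\max})^D .
\end{equation}

\begin{lemma}\label{lem:trunc}
If $\eps<t<\eps+s_0$, then $\nu_{t,D}\preceq\nu_{\eps'}$.
\end{lemma}

\begin{proof}
Use a superscript $(k)$ for the observations restricted to $T_k$ and to revealed labels at depth less than $k$. For $k=0$ both beliefs equal $\pi$. Suppose that $\nu^{(k)}_{t,D}\preceq\nu^{(k)}_{\eps'}$. Let $\beta$ be the belief at the root, of law $\cB\nu^{(k)}_{t,D}$, before its own label is possibly revealed. It equals $\pi$ when the root has no children, which has probability $e^{-d}$. Apply Lemma \ref{lem:rare} to the event $E$ that the root has more than $D$ child hyperedges. For each test function,
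\[
\nu^{(k+1)}_{t,D}(g)=(1-t)\,\dE[g(\beta)\ind_{E^c}]
\ge(1-t)(1-s_0)\,(\cB\nu^{(k)}_{t,D})(g)
\ge(1-\eps')\,(\cB\nu^{(k)}_{\eps'})(g)=\nu^{(k+1)}_{\eps'}(g).
\]
Let $k\to\infty$ and use martingale convergence.
\end{proof}

For a $\sigma$-field $\cF$ that determines $T_\ell$, define
\[
R_\ell(\cF)=\sum_{|x|=\ell}\ \sum_{a,b\in[r]}\Cov\big(\ind\{\sigma_\rho=a\},\ind\{\sigma_x=b\}\ \big|\ \cF\big)^2 .
\]

\begin{lemma}\label{lem:stable}
For almost every $t\in(0,1)$, we have $\dE R_\ell(\cF_t)\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
The function $\psi(t)=\dE\|\beta_{t,D}\|_2^2$ is nondecreasing, so it has a finite derivative at almost every $t$. Fix such a $t$. Let $\beta^{+x}$ be the belief given $\cF_t$ and $\sigma_x$, and put $J_x=\dE[\|\beta^{+x}-\beta_{t,D}\|_2^2\mid\cF_t]$.

In passing from $t$ to $t'>t$, each unrevealed vertex is revealed independently with probability $s=(t'-t)/(1-t)$. Keep only the new labels in $T_k$, and then only the outcomes in which there is exactly one of them. By orthogonality of martingale increments,
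\[
\psi(t')-\psi(t)\ge\dE\Big[s(1-s)^{|T_k|}\sum_{|x|\le k}J_x\Big],
\]
where $|T_k|$ is the number of vertices. Divide by $s$, let $t'\downarrow t$, and then let $k\to\infty$. Monotone convergence gives $\dE\sum_xJ_x\le\psi'(t)<\infty$. On the other hand,
\[
J_x=\sum_{a,b}\frac{\Cov(\ind\{\sigma_\rho=a\},\ind\{\sigma_x=b\}\mid\cF_t)^2}{\dP(\sigma_x=b\mid\cF_t)},
\]
with the convention $0/0=0$. The denominators are at most $1$, so $\sum_\ell\dE R_\ell(\cF_t)<\infty$.
\end{proof}

\section{Simulation by simpler functions}\label{sec:sim}

This section only concerns probability laws on a finite product space $[r]^\Lambda$. We write $\mathsf Q^x$ for the marginal of a law $\mathsf Q$ at $x\in\Lambda$.

\subsection{Equalizing the marginals}

\begin{lemma}\label{lem:equal}
Let $(\sigma_x)_{x\in\Lambda}$ have law $\mathsf Q$, and let $\Lambda$ be partitioned into $q-1$ parts. Assume that for each part there is a $\sigma$-field, which determines the coordinates outside the part, given which the coordinates in the part are independent and take each value with probability at least $\kappa_1$. Put $c_0=\kappa_1^2/(4\sqrt q)$, and let $0<\gamma<1$. If laws $(\mathsf m_x)_{x\in\Lambda}$ on $[r]$ satisfy
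\[
\sum_{x\in\Lambda}\|\mathsf m_x-\mathsf Q^x\|_1^2\le(c_0\gamma)^2,
\]
then there is a function $\zeta:[r]^\Lambda\to[-\gamma,\gamma]$ such that $(1+\zeta)\mathsf Q$ is a probability law with marginals $\mathsf m_x$.
\end{lemma}

\begin{proof}
Consider the set of vectors $(\dE[\zeta\ind\{\sigma_x=b\}])_{x,b}$ with $|\zeta|\le\gamma$ and $\dE\zeta=0$. It is compact and convex, and we must show that it contains $(\mathsf m_x-\mathsf Q^x)_x$. By separation, it is enough to show the following. For all functions $\phi_x:[r]\to\mathbb R$, with $Z=\sum_x\phi_x(\sigma_x)$, some admissible $\zeta$ satisfies
\begin{equation}\label{eq:sep}
\dE[\zeta Z]\ge\sum_x\sum_b\phi_x(b)\big(\mathsf m_x(b)-\mathsf Q^x(b)\big).
\end{equation}
Put $\Omega^2=\sum_x\osc(\phi_x)^2$, where $\osc=\max-\min$. By Cauchy--Schwarz, the right side of \eqref{eq:sep} is at most $c_0\gamma\Omega$.

Let $z$ be a median of $Z$. Take $\zeta=\gamma\,\mathrm{sign}(Z-z)$, with the value on $\{Z=z\}$ chosen so that $\dE\zeta=0$. Then $\dE[\zeta Z]=\gamma\,\dE|Z-z|$. Choose a part $\Lambda'$ that contributes at least $\Omega^2/q$ to $\Omega^2$, and condition on its $\sigma$-field. Let $(\sigma'_x)_{x\in\Lambda'}$ be a conditionally independent copy of its coordinates. The variables $\xi_x=\phi_x(\sigma_x)-\phi_x(\sigma'_x)$ are independent and symmetric, with $\dE|\xi_x|\ge\kappa_1^2\osc(\phi_x)$. Symmetrization, Khintchine's inequality and Jensen's inequality give, conditionally,
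\[
\dE|Z-z|\ge\frac12\dE\Big|\sum_{x\in\Lambda'}\xi_x\Big|
\ge\frac14\dE\Big(\sum_{x\in\Lambda'}\xi_x^2\Big)^{1/2}
\ge\frac14\Big(\sum_{x\in\Lambda'}(\dE|\xi_x|)^2\Big)^{1/2}\ge c_0\Omega .
\]
This proves \eqref{eq:sep}.
\end{proof}

We always take the solution $\zeta$ of least Euclidean norm. It is a Borel function of $\mathsf Q$ and $(\mathsf m_x)$.

\subsection{A hierarchy of functions}

Fix an integer $m\ge2$ and put $K=m^2$. Consider triples $(k,J,j)$ with $k\ge0$, $K<J\le2K$ and $0\le j\le2^J$. Let $\cC(k,J,j)$ be the class of functions
\[
F(w)=\Phi(f_1(w),\dots,f_J(w)),
\]
where the $f_i$ are formulas of depth at most $k$, and $\Phi:\{0,1\}^J\to[r]$ either ignores one of its variables or is constant outside a set of at most $j$ points. List these classes in the lexicographic order of the triples, as $\cC_0,\cC_1,\dots$. Each value of $k$ accounts for $B=\sum_{J=K+1}^{2K}(2^J+1)$ of them. We record four properties.
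\begin{enumerate}
\item[(a)] Every class is closed under composition with maps $[r]\to[r]$.
\item[(b)] The functions in $\cC_0$ are $K$-juntas.
\item[(c)] $\cC_{Bk}=\cC(k,K+1,0)$ contains every function of one formula of depth at most $k$.
\item[(d)] A class with $j=0$, other than $\cC_0$, is contained in its predecessor.
\end{enumerate}
For (d), note that $\cC(k,J,0)$ consists of the functions of $J-1$ formulas of depth at most $k$. When $J=K+1$ and $k\geq1$, these are functions of $2K$ formulas of depth at most $k-1$.

\begin{lemma}\label{lem:approx}
Let $J>m^2$ and $j\geq1$. Suppose that $\Phi:\{0,1\}^J\to[r]$ is constant outside a set of at most $j$ points. Then there is a random function $\Phi'$, which either ignores a variable or is constant outside at most $j-1$ points, such that $\dP(\Phi'(z)\ne\Phi(z))\le1/m$ for every $z$.
\end{lemma}

\begin{proof}
Let $a$ be the constant value, and $E=\{z:\Phi(z)\ne a\}$. If $|E|\ge m$, change the value of $\Phi$ to $a$ at a uniform point of $E$.

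If $|E|<m$, choose a uniform coordinate $l\in[J]$. Write $z^0,z^1$ for $z$ with coordinate $l$ set to $0$ and to $1$. Put $\Phi'(z)=\Phi(z^0)$ if $z^0\in E$, and $\Phi'(z)=\Phi(z^1)$ otherwise. Then $\Phi'$ ignores coordinate $l$. It can differ from $\Phi$ at $z$ only if flipping that coordinate of $z$ gives a point of $E$. This has probability at most $|E|/J<1/m$.
\end{proof}

\subsection{Exact simulation}

\begin{lemma}\label{lem:sim}
For every integer $L$ and every $\kappa_2\in(0,1)$, there is a choice of $m$ with the following property. Let $|\Lambda|\le L$. Let $\mathsf Q_1,\dots,\mathsf Q_r$ be laws on $[r]^\Lambda$ that give mass at least $\kappa_2$ to each point, and whose marginals $\mathsf Q_a^x$ do not depend on $a$. Then for every $i\geq0$ and $F\in\cC_{i+1}$, there is a random family $(F_x)_{x\in\Lambda}$ of functions in $\cC_i$ such that
\[
(F_x(w))_{x\in\Lambda}\sim\mathsf Q_{F(w)}\qquad\text{for every }w.
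\]
\end{lemma}

\begin{proof}
If $F\in\cC_i$, draw $y^a\sim\mathsf Q_a$ for each $a$ and put $F_x(w)=y^{F(w)}_x$. These functions lie in $\cC_i$ by (a).

Otherwise, by (d), we have $\cC_{i+1}=\cC(k,J,j)$ and $\cC_i=\cC(k,J,j-1)$. Moreover $F(w)=\Phi(z)$, where $z=(f_1(w),\dots,f_J(w))$ and $\Phi$ is as in Lemma \ref{lem:approx}. Take $\Phi'$ from that lemma and put
\[
e_a(z)=\dP(\Phi'(z)=a)-\ind\{\Phi(z)=a\}.
\]
Then $|e_a(z)|\le1/m$ and $\sum_ae_a(z)=0$. Let $\mathsf U$ be the uniform law on $[r]^\Lambda$, put $\lambda=\kappa_2/2$, and write
\[
\mathsf Q_a=\lambda\mathsf U+(1-\lambda)\widetilde{\mathsf Q}_a ,
\]
where the $\widetilde{\mathsf Q}_a$ are probability laws. We use one of two procedures, chosen at random.

\paragraph{Main procedure.} With probability $1-\lambda$, draw $\Phi'$ and, independently, $y^a\sim\widetilde{\mathsf Q}_a$ for each $a$. Put $F_x(w)=y_x^{\Phi'(z)}$. These functions lie in $\cC_i$. The contribution of this procedure to the law of $(F_x(w))_x$ is
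\[
(1-\lambda)\Big(\widetilde{\mathsf Q}_{\Phi(z)}+\sum_ae_a(z)\widetilde{\mathsf Q}_a\Big)
=\mathsf Q_{\Phi(z)}-\lambda\mathsf U+\sum_ae_a(z)(\mathsf Q_a-\mathsf Q_1).
\]

\paragraph{Correction.} It remains, with probability $\lambda$, to produce the law
\begin{equation}\label{eq:corr}
\mathsf U-\lambda^{-1}\sum_ae_a(z)(\mathsf Q_a-\mathsf Q_1)
\end{equation}
by functions in $\cC_i$. Fix an orthogonal basis of the functions on $[r]$, for the uniform measure, which contains the constant $1$ and whose elements are bounded by $1$. Expand the density of $\mathsf Q_a-\mathsf Q_1$ with respect to $\mathsf U$ in the product basis $\chi=\prod_{x\in\Lambda}\chi_x$. The coefficients are bounded in terms of $r$ and $L$. Since the marginals agree, only products with at least two nonconstant factors occur. If none occurs, then \eqref{eq:corr} is $\mathsf U$ and we use constant functions.

Write $z'=(z_1,\dots,z_{J-1})$ and $e_a(z)=e_a^0(z')+(-1)^{z_J}e_a^1(z')$, where $|e^0_a|,|e^1_a|\le1/m$. The density of \eqref{eq:corr} is then the average of a list of at most $2r^L$ functions of the form
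\begin{equation}\label{eq:term}
y\longmapsto1+\varphi(z')\,\varsigma(z_J)\,\chi(y),\qquad \varsigma(z_J)\in\{\pm1\},\qquad|\varphi(z')|\le\frac{C(r,L)}{\lambda m}.
\end{equation}
The list is indexed by $\chi$ and by the two choices $\varsigma=1$ and $\varsigma=(-1)^{z_J}$, so its index set does not depend on $z$. Choose $m\geq2$ so large that $|\varphi|\le1$.

Pick a term of the list uniformly, a coordinate $x_0$ at which $\chi_{x_0}$ is nonconstant, and a uniform sign $\xi$. Sample $y_{x_0}$ and $(y_x)_{x\ne x_0}$ independently, with respective densities
\[
1+\xi\,\varsigma(z_J)\,\chi_{x_0}(y_{x_0})\qquad\text{and}\qquad1+\xi\,\varphi(z')\prod_{x\ne x_0}\chi_x(y_x).
\]
Both are probability densities, because $\chi$ has a second nonconstant factor. Averaging their product over $\xi$ gives \eqref{eq:term}. Do the sampling by inversion, from two uniform variables that are the same for all $z$. Once the randomness is fixed, $y_{x_0}$ is a function of $z_J$, and the other coordinates are functions of $z'$. Each coordinate ignores a variable, so it defines a function $F_x\in\cC_i$.
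\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:propproof}

We first show that information about the root can be added to a hint.

\begin{lemma}\label{lem:upgrade}
If there is a hint whose belief has law $\nu'\preceq\nu$, then there is a hint with the same height, locality and class whose belief has law $\nu$.
\end{lemma}

\begin{proof}
Let $\omega'$ be the given hint and $\beta'$ its belief. Let $\mathsf K(\beta',\mathrm d\beta)$ be the kernel of a martingale coupling from $\nu'$ to $\nu$. Given $\omega'$, $O_h$ and $\sigma_\rho=a$, draw $\beta$ from the probability law $(\beta(a)/\beta'(a))\,\mathsf K(\beta',\mathrm d\beta)$. By Bayes' rule, $\omega=(\omega',\beta)$ has belief $\beta$. This belief has law $\nu$, and its support is contained in that of $\beta'$. Finally, $O_h$ has the same law given $(\omega,\sigma_\rho)$ as given $(\omega',\sigma_\rho)$.
\end{proof}

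\subsection{Choice of constants}

Take $s_0$, $D$ and $\kappa$ from Section \ref{sec:stable}. Fix $t\in(\eps,\eps+s_0)$ at which Lemma \ref{lem:stable} holds, and write $\nu=\nu_{t,D}$. Put
\[
s=\frac{t-\eps}{1-\eps},\qquad\gamma=\frac s2,\qquad\kappa_1=\kappa\,\frac{p_{\min}}{p_{\max}},\qquad c_0=\frac{\kappa_1^2}{4\sqrt q},\qquad R_*=\frac{(c_0\gamma\kappa)^2}r .
\]
By Lemma \ref{lem:stable}, we can choose $\ell\ge1$ with
\begin{equation}\label{eq:ell}
\frac{\dE R_\ell(\cF_t)}{(1-s)R_*}\le\gamma\,\pi_{\min}(1-\eps)e^{-d}.
\end{equation}
Put $L=((q-1)D)^\ell$ and $\kappa_2=\kappa_1^L/2$. Take $m$ from Lemma \ref{lem:sim}. This fixes $K$, $B$ and the classes $\cC_i$. We prove by induction on $i$ that
\begin{equation}\label{eq:ind}
\text{there is a hint of height $\ell i$ and locality $K$ for $\cC_i$ whose belief has law $\nu$.}
\end{equation}
By property (c) and Lemma \ref{lem:trunc}, this gives the proposition with $H=\ell B$.

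For $i=0$ the only leaf is the root. A constant $\omega$ is a hint, with $Y_\rho=F$, by property (b). Its belief is $\pi$, and Lemma \ref{lem:upgrade} gives \eqref{eq:ind}.

\subsection{The inductive step}

Assume \eqref{eq:ind} for $i$. Generate $T_\ell$ with its labels and marks. For each $x$ of depth $\ell$, independently, generate the observation $O^x$ of the subtree of height $\ell i$ below $x$ together with its hint $\omega^x$, conditionally on $\sigma_x$. Let $\beta^x$ be the belief of $\omega^x$ about $\sigma_x$.

\paragraph{Step 1: a preliminary hint.} Let $\omega^0$ consist of the following data:
\begin{itemize}
\item $T_\ell$, the set of its $\eps$-revealed vertices of depth less than $\ell$, and all the hints $\omega^x$;
\item the $(t,D)$-revealed vertices of depth $1,\dots,\ell-1$, with their labels;
\item the label of the root, if it is $(\eps,D)$-revealed.
\end{itemize}
Then $\omega^0$ satisfies Definition \ref{def:hint}(1). Given $\omega^0$, the law of the labels in $T_\ell$ is proportional to
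\begin{equation}\label{eq:post}
\prod_{x\in T_\ell}\pi_{\sigma_x}\ \prod_{e\in T_\ell}p_{\sigma(e)}\ \prod_{|x|=\ell}\frac{\beta^x(\sigma_x)}{\pi_{\sigma_x}},
\end{equation}
restricted to the configurations that agree with the revealed labels.

The same formula describes these labels given $\cF_t$, with each $\beta^x$ replaced by the belief obtained from the revealed labels in the subtree of $x$. That belief also has law $\nu$. So the two conditional laws have the same distribution, except that under $\cF_t$ the root is revealed with an additional independent probability $s$. Write $\beta^0$ for the belief of $\omega^0$. Test functions and $R_\ell$ both vanish when the root is known. Hence
\begin{equation}\label{eq:slack}
\nu(g)=(1-s)\,\dE g(\beta^0),\qquad\dE R_\ell(\cF_t)=(1-s)\,\dE R_\ell(\omega^0).
\end{equation}
Also $\dP(\beta^0=\pi)\ge(1-\eps)e^{-d}$. Let $E$ be the event $R_\ell(\omega^0)>R_*$. Markov's inequality, \eqref{eq:ell} and Lemma \ref{lem:rare} give
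\begin{equation}\label{eq:good}
\dE[g(\beta^0)\ind_{E^c}]\ge(1-\gamma)\,\dE g(\beta^0).
\end{equation}

\paragraph{Step 2: cancelling the bias.} Fix a value of $\omega^0$ outside $E$ for which the root is not revealed. As in \eqref{eq:kappa}, all entries of $\beta^0$ are at least $\kappa$. Let $\Lambda$ be the set of vertices $x$ of depth $\ell$ that have no revealed strict ancestor and for which $\beta^x$ is not a point mass. Then $|\Lambda|\le L$, and $\beta^x\ge\kappa$ entrywise for $x\in\Lambda$. Every other vertex of depth $\ell$ has a known label or lies below a revealed vertex. By \eqref{eq:post}, the labels of these other vertices are conditionally independent of $(\sigma_\rho,\sigma_\Lambda)$.

Let $\mathsf Q_a$ be the law of $\sigma_\Lambda$ given $\omega^0$ and $\sigma_\rho=a$. Partition $\Lambda$ according to the position of each vertex among the $q-1$ children in its hyperedge. Vertices in the same part belong to different hyperedges. By \eqref{eq:post}, given all other labels in $T_\ell$, their labels are independent and take each value with probability at least $\kappa_1$. In particular, $\mathsf Q_a$ gives mass at least $\kappa_1^L$ to each point.

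Let $\mathsf m_x$ be the law of $\sigma_x$ given $\omega^0$ alone. Then
\[
\mathsf Q_a^x(b)-\mathsf m_x(b)=\frac{\Cov(\ind\{\sigma_\rho=a\},\ind\{\sigma_x=b\}\mid\omega^0)}{\beta^0(a)},
\]
and therefore
\[
\sum_{x\in\Lambda}\|\mathsf Q^x_a-\mathsf m_x\|_1^2\le\frac{rR_*}{\kappa^2}=(c_0\gamma)^2 .
\]
Lemma \ref{lem:equal} gives functions $\zeta_a$, bounded by $\gamma$, such that the laws $\mathsf Q'_a=(1+\zeta_a)\mathsf Q_a$ all have marginals $\mathsf m_x$. Since $\gamma\leq1/2$, these laws give mass at least $\kappa_2$ to each point.

Given all the variables constructed so far, toss a coin that shows heads with probability
\[
\frac{1+\zeta_{\sigma_\rho}(\sigma_\Lambda)}{1+\gamma}.
\]
Given $\omega^0$ and $\sigma_\rho=a$, heads has probability $1/(1+\gamma)$, whatever $a$ is. Given heads as well, $\sigma_\Lambda$ has law $\mathsf Q'_a$.

Define $\omega^1$ to consist of $\omega^0$, the coin if it was tossed, and the label $\sigma_\rho$ unless the coin was tossed and shows heads. The belief of $\omega^1$ is $\beta^0$ on heads, and a point mass otherwise. By \eqref{eq:slack} and \eqref{eq:good}, its law $\nu^1$ satisfies
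\[
\nu^1(g)=\frac{\dE[g(\beta^0)\ind_{E^c}]}{1+\gamma}\ge\frac{1-\gamma}{1+\gamma}\,\dE g(\beta^0)\ge(1-s)\,\dE g(\beta^0)=\nu(g).
\]
Thus $\nu^1\preceq\nu$.

\paragraph{Step 3: the encoding.} We check that $\omega^1$ is a hint for $\cC_{i+1}$. Only the case of heads needs an argument. Let $F\in\cC_{i+1}$. Apply Lemma \ref{lem:sim} to the laws $\mathsf Q'_a$, and obtain random functions $F_x\in\cC_i$ for $x\in\Lambda$. For the other vertices of depth $\ell$, independently sample their labels from their joint law given $\omega^0$, and let the $F_x$ be the corresponding constant functions. For each $w$, the vector $(F_x(w))_{|x|=\ell}$ then has the law of the labels at depth $\ell$ given $\omega^1$ and $\sigma_\rho=F(w)$. Each $F_x$ takes values in the support of $\beta^x$.

The coin depends only on $(\omega^0,\sigma_\rho,\sigma_\Lambda)$ and fresh randomness. So, given $\omega^1$, $\sigma_\rho$ and the labels at depth $\ell$, the observations $O^x$ are independent, and $O^x$ has its law given $(\omega^x,\sigma_x)$. Apply the induction hypothesis to $\omega^x$ and $F_x$, independently for each $x$. The resulting $K$-juntas have, for every $w$, the law required by Definition \ref{def:hint}(2).

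Hence $\omega^1$ is a hint of height $\ell(i+1)$ and locality $K$ for $\cC_{i+1}$. Lemma \ref{lem:upgrade} gives \eqref{eq:ind} for $i+1$, and the proposition follows. \qed

\appendix

\section{Proof of Theorem \ref{thm:KS}}\label{sec:KS}

Put $\mathcal I(\eps)=\dE\|\beta_\eps/\pi-1\|_\pi^2$, where the division is entrywise.

\begin{lemma}\label{lem:chi}
If $\theta>1$, then $\inf_{\eps>0}\mathcal I(\eps)>0$. If $\theta<1$, then $\mathcal I(\eps)\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Suppose that $\theta>1$. Let $\phi$ be an eigenvector of $Q$ for $\mu_2$ with $\|\phi\|_\pi=1$. It is orthogonal to the constants. The process
\[
Z_k=((q-1)\mu_2)^{-k}\sum_{|x|=k}\phi(\sigma_x)
\]
is a martingale, and $\Gamma=\sup_k\dE Z_k^2$ is finite when $\theta>1$ \cite[Section 8]{SZ}. Let $\widehat Z_k$ be the same expression restricted to $\eps$-revealed vertices and divided by $\eps$. Then
\[
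\dE[\widehat Z_k\,\phi(\sigma_\rho)]=1,\qquad\dE\widehat Z_k^2\le\Gamma+\theta^{-k}/\eps .
\]
Since $\widehat Z_k$ is observed, we may replace $\phi(\sigma_\rho)$ in the first identity by its conditional mean $\langle\beta_\eps/\pi-1,\phi\rangle_\pi$. Cauchy--Schwarz and $k\to\infty$ give $\mathcal I(\eps)\ge1/\Gamma$.

Suppose now that $\theta<1$. Let $\mathcal I_k=\dE\|\beta^{(k)}_\eps/\pi-1\|_\pi^2$, so that $\mathcal I_0=0$ and $\mathcal I_k\le r-1$. For each child $x$ of the root, let $\beta^x$ be the belief from $k$ rounds in its subtree, and put $y_x=\beta^x/\pi-1$. Let $\dE_0$ be the expectation under which, given $T_1$, the observations in these subtrees are independent with their marginal laws. Under $\dE_0$ the $y_x$ are independent and centered. The likelihood ratio of the observations given $\sigma_\rho=a$ is
\[
\mathsf L(a)=\dE\Big[\prod_{|x|=1}(1+y_x(\sigma_x))\ \Big|\ \sigma_\rho=a\Big]=1+\mathsf L_1(a)+\mathsf L_2(a),
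\]
where the expectation is over the labels of the children only. Here $\mathsf L_1=d^{-1}\sum_xQy_x$, and $\mathsf L_2$ collects the products over two or more children.

Terms indexed by different sets of children are orthogonal under $\dE_0$. We have $\langle y_x,1\rangle_\pi=0$ and $\|y_x\|_\infty^2\le\|y_x\|_\pi^2/\pi_{\min}$. The number $N'$ of children has mean $(q-1)d$ and finite exponential moments of all orders. Therefore
\[
\dE_0\|\mathsf L_1\|_\pi^2\le\theta\mathcal I_k,\qquad
\dE_0\|\mathsf L_2\|_\pi^2\le\dE\sum_{j\ge2}\binom{N'}j\Big(\frac{\mathcal I_k}{\pi_{\min}}\Big)^j\le C\mathcal I_k^2,
\]
where $C$ denotes constants that depend only on the model.

Put $\bar{\mathsf L}=\langle\mathsf L,1\rangle_\pi=1+\langle\mathsf L_2,1\rangle_\pi$ and $\mathsf V=\|\mathsf L-\bar{\mathsf L}\|_\pi^2\le\|\mathsf L_1+\mathsf L_2\|_\pi^2$. The observations have density $\bar{\mathsf L}$ with respect to the reference law. Before the root is possibly revealed, its belief is $\pi\mathsf L/\bar{\mathsf L}$. In particular $\sqrt{\mathsf V}/\bar{\mathsf L}\le\pi_{\min}^{-1/2}$. It follows that
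\[
\mathcal I_{k+1}\le\eps r+\dE_0\frac{\mathsf V}{\bar{\mathsf L}}
\le\eps r+\dE_0\mathsf V+\pi_{\min}^{-1/2}\,\dE_0\big[|1-\bar{\mathsf L}|\sqrt{\mathsf V}\big]
\le\eps r+\theta\mathcal I_k+C\mathcal I_k^{3/2}.
\]
For small $\eps$, induction gives $\mathcal I_k\le2r\eps/(1-\theta)$ for all $k$. Let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KS}]
Take $\cA=[r]$ and $u(a,\alpha)=\pi_{\min}\ind\{a=\alpha\}/\pi_a$. The score of an estimator is then $r\pi_{\min}$ times the expectation of the term $\tau=\mathrm{id}$ in its overlap. For $y=\beta/\pi-1$ we have $V(\beta)=\pi_{\min}(1+\max_ay_a)$. Since $\langle y,1\rangle_\pi=0$ and $|y_a|\le1/\pi_{\min}$,
\[
\tfrac12\pi_{\min}\|y\|_\pi^2\le\max_ay_a\le\pi_{\min}^{-1/2}\|y\|_\pi .
\]
Consequently
\begin{equation}\label{eq:compare}
\tfrac12\pi_{\min}^2\,\mathcal I(\eps)\le\BP(\eps)-\pi_{\min}\le\sqrt{\pi_{\min}\,\mathcal I(\eps)} .
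\end{equation}
Part (1) follows from \eqref{eq:compare}, Lemma \ref{lem:chi} and Theorem \ref{thm:opt}(1).

For part (2), use \eqref{eq:compare} and Lemma \ref{lem:chi} to choose $\eps_0<1/3$ with $\BP(3\eps_0)\le\pi_{\min}+r\pi_{\min}\eta/4$. Suppose that an estimator has $\dE\ov\ge1/r+\eta$ at some rate $\eps\le\eps_0$. We build an estimator for the rate $2\eps_0$.

Using random bits, represent the revealed set as the union of two independent sets, one of rate $\eps$ and one of rate at least $\eps_0$. Run the given estimator with the first set. Next, sample a constant number of uniform vertices. On those that belong to the second set, we know both $\sigma_x$ and $\hat\sigma_x$. Choose the permutation $\tau$ with the best empirical overlap on these vertices, and output $\tau\circ\hat\sigma$. If the constant is large enough, the law of large numbers shows that the score is at least
\[
r\pi_{\min}\Big(\frac1r+\frac\eta2\Big)\ge\BP(2\eps_0+)+\frac{r\pi_{\min}\eta}4
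\]
for large $n$. The new estimator adds only constant depth and polynomial size, and needs only AND, OR and NOT gates. Parts (2) and (3) of Theorem \ref{thm:opt}, applied at the rate $2\eps_0$, complete the proof.
\end{proof}

\end{document}
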